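\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\codim}{codim}
\newcommand{\A}{\mathbb A}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Frobenius Traces and Integrability]{Frobenius Traces and Integrability over Local Function Fields}
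\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Frobenius trace map of a polynomial ring, we prove that the log canonical threshold controls local integrability over every local field of positive characteristic, without assuming resolution of singularities. We also deduce a positive characteristic form of the pushforward theorem of Aizenbud and Avni.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $F$ be a non-archimedean local field, let $X$ be a smooth $F$-variety, and let $\fa$ be a nonzero ideal sheaf on $X$. Write $\lct_F(\fa)$ for the supremum of the numbers $s$ such that $|\fa|^{-s}$ is locally integrable on $X(F)$. This number determines the half-plane of convergence of the Igusa zeta functions of $\fa$. Write $\lct(\fa)$ for the log canonical threshold of $\fa$ over an algebraic closure of $F$. In characteristic zero, a change of variables along a log resolution (cf.\ \cite{Ig}) gives
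\begin{equation}\label{eq:problem}
\lct_F(\fa)\geq\lct(\fa).
\end{equation}
Resolution also underlies the theorem of Aizenbud and Avni \cite{AA}: a flat morphism of smooth varieties whose fibers have rational singularities sends smooth compactly supported measures to measures with continuous density.

In characteristic $p$ it has been an open problem to prove such results in general. They are available when suitable resolutions are known to exist, and for reductions of a fixed situation in characteristic zero modulo sufficiently large primes (cf.\ \cite{CGH}). The best general results we know are due to Glazer and Hendel. They prove that $\lct_F$ is positive, with an effective lower bound \cite{GH}, and that pushforwards along a generically smooth morphism lie in $L^{1+\eta}$ for some $\eta>0$ (the appendix to \cite{AGKS2}).

Zhu \cite{Zh} showed that $\lct(\fa)$ is determined by dimensions of jet schemes in every characteristic. The difficulty is to pass from the dimension of a jet scheme to its number of rational points, since B\'ezout's theorem loses a factor exponential in the order of the jets. For instance, Aizenbud, Gourevitch, Kazhdan, and Sayag \cite{AGKS1, AGKS2} assume resolution of singularities in order to derive $L^r$ bounds for the Chevalley map of $\mathfrak{gl}_n$ from bounds on jet schemes. With Avni, they later treated this map and its unitary analogue unconditionally by a different method \cite{AAGKS1, AAGKS2}. In this paper we make the passage from dimensions to volumes for arbitrary ideals and morphisms.

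\subsection{Thresholds and pushforwards}

From now on $F=\Fq((t))$, of characteristic $p$. We prove (\ref{eq:problem}) for every $p$, every $q$, and every dimension. More precisely (Theorem \ref{th:threshold}),
\begin{equation}
\lct(\fa)=\inf_{E/F\ \mathrm{finite}}\lct_E(\fa).
\end{equation}
In terms of point counts (Corollary \ref{cor:count}), if $Z$ is a scheme of finite type over $\Fq$ with jet schemes $Z_m$, then
\begin{equation}
\#Z_m(\Fq)\leq q^{\dim Z_m+o(m)}.
\end{equation}

Next let $\pi:X\to Y$ be a morphism of smooth $F$-varieties. We show that $\pi$ is jet-flat if and only if, over all finite extensions of $F$, pushforwards of smooth compactly supported measures have densities in $L^r$ for all $r<\infty$. Under a slightly stronger condition on jets we show that the densities are H\"older continuous (Theorem \ref{th:push}). In characteristic zero this stronger condition is equivalent to the hypothesis of \cite{AA}. In characteristic $p$ it holds for every flat morphism whose geometric fibers are $F$-rational, so the Aizenbud--Avni theorem is true with ``$F$-rational'' in place of ``rational'' (Corollary \ref{cor:split}). The limits of these results are listed in Remarks \ref{rem:end}.

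\subsection{Details}

One step of our argument resembles the trace methodology of Hague \cite[\S1.3]{Ha}, which has its origin in \cite{KLT}. There one studies a subring of a polynomial ring by multiplying by a well-chosen element and then applying the Frobenius trace map $\Tr$. The element is a matrix coefficient of the Steinberg module, and its trace is determined by its extreme term. We use the same trace map to study a valuation ring of $k(x_1,\ldots,x_n)$. We apply the map to a product $\sigma$ of monic polynomials, whose trace is similarly controlled by its leading term.

Given a real valuation $v$, we define in \S\ref{sub:delta} a number $\delta(v)$ which bounds the effect of $\Tr$ on $v$. We show that there are polynomials $g_1,\ldots,g_n$ for which
\begin{equation}\label{eq:kahler}
v(g_1\cdots g_n)-v(\Jac g)
\end{equation}
is nearly as large as $\delta(v)$. In \S\ref{sub:phi} we construct monic polynomials $\phi_j$ and $\psi_j$ adapted to $v$, and in \S\ref{sub:sigma} we take the trace of $\sigma=\prod\phi_j^{p-1}\psi_j$. This bounds $\delta(v)$ from below, up to a small error, by the log discrepancy of a nearby divisorial valuation (\S\ref{sub:compare}). If there were no wild ramification one could simply take $g_j=\phi_j$. The trace map is what handles the wild case.

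In \S\ref{sec:main} we regard limits of points of $F^n$ as valuations. By compactness, finitely many tuples $g$ serve for all points at once. The change of variables formula for these tuples then does the work usually done by a resolution.

Several ideas in \S\ref{sec:trace} come from earlier work. The supremum of (\ref{eq:kahler}) is the additive form of Temkin's K\"ahler seminorm \cite{Te}. Temkin studies how that seminorm is governed by its values at divisorial points, and Theorem \ref{th:valuative} should be regarded as a form of this principle, for which we give a direct proof. Measuring the log discrepancy of an arbitrary valuation by Frobenius-linear maps is an idea developed by Canton \cite{Ca}. The $\phi_j$ are key polynomials in the sense of \cite{Ma}, constructed from minimal pairs as in \cite{APZ}.

\section{The trace map at a valuation}\label{sec:trace}

\subsection{Setup}

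In this section $k$ is any algebraically closed field of characteristic $p$. All valuations are real-valued and trivial on $k$. Set $K_j:=k(x_1,\ldots,x_j)$ and $L:=K_n$. Write $k[x]:=k[x_1,\ldots,x_n]$ and $dx:=dx_1\wedge\cdots\wedge dx_n$.

\subsubsection{}

\begin{definition}
Each $f\in K_j$ has a unique expression $f=\sum_a f_a^p\,x^a$, where $a$ runs over $\{0,\ldots,p-1\}^j$ and $f_a\in K_j$. The \textbf{trace map} of $K_j$ is $\Tr_j f:=f_{(p-1,\ldots,p-1)}$. We write $\Tr:=\Tr_n$.
\end{definition}

On polynomials this is the trace map used in \cite{Ha}. For $c_i\in K_{j-1}$ we have
\begin{equation}\label{eq:trace step}
\Tr_j\Big(\sum_i c_ix_j^i\Big)=\sum_i\Tr_{j-1}(c_{pi+p-1})\,x_j^i .
\end{equation}

\subsubsection{}

A valuation $w$ of a function field over $k$ is \textbf{divisorial} if $w=\lambda\ord_D$, with $\lambda>0$ and $D$ a prime divisor on a normal model. For a nonzero rational top form $\omega$ set
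\begin{equation}
A_\omega(w):=\lambda(1+\ord_D\omega).
\end{equation}
Thus $A_{f\omega}(w)=A_\omega(w)+w(f)$. If $w$ has a center on a smooth variety $X$, its \textbf{log discrepancy} is $A(w):=A_\omega(w)$, where $\omega$ generates the canonical bundle at the center.

\begin{definition}
Let $\fa_1,\ldots,\fa_l$ be nonzero ideal sheaves on a smooth $k$-variety $X$ and let $c_i\geq0$ be real numbers. The pair $(X,\prod\fa_i^{c_i})$ is \textbf{log canonical} if $A(w)\geq\sum c_iw(\fa_i)$ for every divisorial $w$ with a center on $X$. The threshold $\lct(\fa)$ is the supremum of the $c$ for which $(X,\fa^c)$ is log canonical.
\end{definition}

\subsubsection{}

A valuation $w$ of a rational function field $K(y)$ is \textbf{Gauss of weight $\gamma$} if $w(\sum c_iy^i)=\min_i(w(c_i)+i\gamma)$ for all $c_i\in K$. We use two standard facts.

\begin{itemize}
\item[(G)] If $K'/K$ is algebraic, then every extension to $K'(y)$ of a Gauss valuation of $K(y)$ is Gauss.
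\item[(N)] Let $K'/K$ have finite degree $N$ and let $f\in K'^{\times}$ have characteristic polynomial $T^N+a_1T^{N-1}+\cdots+a_N$. Let $w_0$ be a valuation of $K$. Then $w(f)=\lambda$ for \emph{every} extension $w$ of $w_0$ to $K'$ if and only if $w_0(a_i)\geq i\lambda$ for all $i$, with equality for $i=N$.
\end{itemize}

For (G) we may take $K'$ algebraically closed. If $w(y-a)>\min(\gamma,w(a))$ for some $a\in K'$, then the minimal polynomial of $a$ over $K$ has a value larger than its Gauss value, which is impossible. Fact (N) is read off from the Newton polygon.

\subsection{The invariant $\delta(v)$}\label{sub:delta}

\subsubsection{}

Let $v$ be a valuation of $L$. Put $M_j:=L^p(x_1,\ldots,x_j)$, so that $M_0=L^p$, $M_n=L$, and each $M_j/M_{j-1}$ is purely inseparable of degree $p$. Set
\begin{equation}
\delta_j:=\sup_{a\in M_{j-1}}v(x_j-a),\qquad \delta(v):=\sum_{j=1}^n\delta_j\in\mathbb R\cup\{\infty\}.
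\end{equation}

\begin{lemma}\label{lem:trace bound}
If $\Tr f\neq0$, then $v(f)-p\,v(\Tr f)\leq(p-1)\delta(v)$.
\end{lemma}

\begin{proof}
We may assume $\delta(v)<\infty$. We first show that
\begin{equation}\label{eq:monic}
v(P(x_j))\leq(p-1)\delta_j
\end{equation}
for every monic $P\in M_{j-1}[T]$ of degree $p-1$. This is an averaging argument as in \cite{Ax}. Embed $M_j$ in an algebraic closure of the completion $\widehat M$ of $M_{j-1}$. Automorphisms of this algebraic closure over $\widehat M$ preserve the valuation, and they fix $x_j$ because $x_j^p\in M_{j-1}$. A root $\zeta$ of $P$ has degree less than $p$ over $\widehat M$, so the mean $b$ of its conjugates is defined and lies in $\widehat M$. Hence
\[
v(x_j-\zeta)\leq v(x_j-b)\leq\delta_j,
\]
the second inequality holding because $M_{j-1}$ is dense in $\widehat M$. Summing over the roots gives (\ref{eq:monic}).

Now put $f_n:=f$, and let $f_{j-1}\in M_{j-1}$ be the coefficient of $x_j^{p-1}$ when $f_j\in M_j$ is written in the basis $1,x_j,\ldots,x_j^{p-1}$. Then $f_0=(\Tr f)^p$, so no $f_j$ is zero. By (\ref{eq:monic}) we have $v(f_j)\leq v(f_{j-1})+(p-1)\delta_j$. Adding these inequalities proves the lemma.
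\end{proof}

\subsubsection{}

For $g=(g_1,\ldots,g_n)$ write $\Jac g:=\det(\partial g_j/\partial x_i)$.

\begin{lemma}\label{lem:jacobian}
For every real $\lambda<\delta(v)$ there are $g_1,\ldots,g_n\in k[x]$ with $\Jac g\neq0$ and $\sum v(g_j)-v(\Jac g)>\lambda$.
\end{lemma}

\begin{proof}
Choose $h_j=x_j-a_j$ with $a_j\in M_{j-1}$ and $\sum v(h_j)>\lambda$. Since $\partial a_j/\partial x_i=0$ for $i\geq j$, we have $\Jac h=1$. Write each $h_j$ as a quotient of polynomials and expand $\bigwedge dh_j/h_j$. This gives
\[
\frac1{h_1\cdots h_n}=\sum_g\pm\frac{\Jac g}{g_1\cdots g_n},
\]
where each $g_j$ is the numerator or the denominator of $h_j$. Some nonzero term on the right has value at most $-\sum v(h_j)$.
\end{proof}

\subsection{The polynomials $\phi_j$ and $\psi_j$}\label{sub:phi}

\subsubsection{One variable}

\begin{lemma}\label{lem:one variable}
Let $v$ be a valuation of a rational function field $K(y)$ which is nontrivial on $K$, and let $S\subset K(y)^\times$ be finite. There is a monic separable $\phi\in K[y]$ of some degree $d\geq1$ with the following properties.
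\begin{enumerate}
\item $v$ is bounded above on the monic polynomials of degree $d-1$.
\item Let $w$ be a valuation of $K(y)$ which equals $v$ on $K$ and is Gauss of weight $v(\phi)$ on $K(\phi)$. Then $w=v$ on $S$ and on all nonzero polynomials of degree less than $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ consists of polynomials and contains $y$. Extend $v$ to $\overline K(y)$, and embed $\overline K$ isometrically in an algebraic closure of the completion $\widehat K$. Let $r_0$ be the maximum of $v(y-\zeta)$ over the roots $\zeta$ of the members of $S$, and set
\[
B:=\{\zeta\in\overline K: v(y-\zeta)\geq r_0\}.
\]
If $\xi\in B$ and $P\in K[y]$ is monic of degree $e\geq1$ with $v(P(\xi))\geq er_0$, then $P$ has a root in $B$. So if a monic polynomial over $\widehat K$ has a root in $B$, the same is true of every sufficiently close monic polynomial over $K$ of the same degree.

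Let $\phi\in K[y]$ be monic, with a root in $B$, and of the least possible degree $d$. Since $v$ is nontrivial on $K$, a small perturbation makes $\phi$ separable. Moreover $\phi$ is irreducible over $\widehat K$, for otherwise we could approximate a proper factor by a polynomial over $K$ and lower $d$. A polynomial of degree less than $d$ has no root in $B$, which gives (1) with the bound $(d-1)r_0$.

Fix a root $\xi$ of $\phi$. For nonzero $f=c\prod(y-\zeta)\in K[y]$ and $r\in\mathbb R$ put
\begin{equation}
h_f(r):=v(c)+\sum_\zeta\min\big(r,v(\xi-\zeta)\big).
\end{equation}
The roots of $\phi$ are conjugate over $\widehat K$, so $h_f$ does not depend on $\xi$. Note that $h_\phi$ is strictly increasing. If $u$ is any valuation of $\overline K(y)$ equal to $v$ on $\overline K$, the ultrametric inequality gives
\begin{equation}\label{eq:disc}
u(f)=h_f\big(u(y-\xi)\big)\quad\text{if $u(y-\zeta)\leq u(y-\xi)$ for all roots $\zeta$ of $f$}.
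\end{equation}
Choose $\xi$ with $r_1:=v(y-\xi)$ maximal. Then $r_1\geq r_0$. By (\ref{eq:disc}), we have $v(f)=h_f(r_1)$ if $f=\phi$, if $f\in S$, or if $\deg f<d$.

Now let $w$ be as in (2). Extend it to $\overline K(y)$. After composing with an automorphism of $\overline K/K$ we may assume $w=v$ on $\overline K$. Choose a root $\xi'$ of $\phi$ with $w(y-\xi')$ maximal. Then
\[
h_\phi\big(w(y-\xi')\big)=w(\phi)=v(\phi)=h_\phi(r_1),
\]
so $w(y-\xi')=r_1$. Suppose that $w(y-\zeta)>r_1$ for some $\zeta\in\overline K$. For each root $\xi''$ of $\phi$, the quotient $(\zeta-\xi'')/(y-\xi'')$ then differs from $1$ by an element of positive value. Multiplying over the roots gives $w(\phi-\phi(\zeta))>w(\phi)$. This is impossible, since $w$ is Gauss on $\overline K(\phi)$ by (G). Thus (\ref{eq:disc}) gives $w(f)=h_f(r_1)$ for every $f$, and (2) follows.
\end{proof}

\subsubsection{Several variables}

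Suppose that $\phi_j\in K_{j-1}[x_j]$ is monic and separable of degree $d_j\geq1$, for $1\leq j\leq n$. Then the $\phi_j$ are algebraically independent and $L$ is finite and separable over $L_0:=k(\phi_1,\ldots,\phi_n)$. For $\gamma\in\mathbb R^n$ let $w_\gamma$ be the monomial valuation of $L_0$ with $w_\gamma(\phi_j)=\gamma_j$.

\begin{proposition}\label{pr:system}
Let $v$ be a valuation of $L$ with $v(x_1)>0$, let $S\subset L^\times$ be finite, and let $\eta>0$. There are $\phi_j$ as above and monic $\psi_j\in K_{j-1}[x_j]$ of degree $d_j-1$ such that:
\begin{enumerate}
\item $v(P)\leq v(\psi_j)+\eta$ for every monic $P\in K_{j-1}[x_j]$ of degree $d_j-1$;
\item for $\gamma^0:=(v(\phi_1),\ldots,v(\phi_n))$, every extension of $w_{\gamma^0}$ to $L$ agrees with $v$ on $S\cup\{\psi_1,\ldots,\psi_n\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S_n:=S$ and proceed downward from $j=n$ to $j=2$. Given a finite set $S_j\subset K_j^\times$, apply Lemma \ref{lem:one variable} to $K_{j-1}(x_j)$ to obtain $\phi_j$. By part (1) of that lemma we can choose $\psi_j$ satisfying (1). Take the characteristic polynomials over $K_{j-1}(\phi_j)$ of the members of $S_j\cup\{\psi_j\}$, and write each of their coefficients $a_i$ as a quotient of polynomials in $\phi_j$. Let $S_{j-1}\subset K_{j-1}^\times$ be the set of nonzero coefficients of these numerators and denominators. Finally put $\phi_1:=x_1$ and $\psi_1:=1$.

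Let $w$ extend $w_{\gamma^0}$. We show by upward induction that $w=v$ on $S_j\cup\{\psi_j\}$. Since $w(x_1)=v(x_1)>0$, we have $w=v$ on $K_1$. Let $j\geq2$. The field $K_{j-1}$ is algebraic over $k(\phi_1,\ldots,\phi_{j-1})$, so by (G) the valuation $w$ is Gauss of weight $v(\phi_j)$ on $K_{j-1}(\phi_j)$. Let $v_0$ be the Gauss valuation of this field which has the same weight and equals $v$ on $K_{j-1}$. Since $w=v$ on $S_{j-1}$, we have $w(a_i)=v_0(a_i)$ for all the coefficients $a_i$ above.

Let $f\in S_j\cup\{\psi_j\}$. By Lemma \ref{lem:one variable}(2), the criterion (N) holds for $v_0$ with $\lambda=v(f)$. It therefore holds for the restriction of $w$, and so $w(f)=v(f)$.
\end{proof}

\subsection{The element $\sigma$}\label{sub:sigma}

Keep the notation of Proposition \ref{pr:system} and set
\begin{equation}
\sigma:=\prod_{j=1}^n\phi_j^{\,p-1}\psi_j .
\end{equation}

\begin{proposition}\label{pr:sigma}
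We have $\Tr\sigma\neq0$ and $v(\Tr\sigma)\leq\sum v(\psi_j)+n\eta$. Consequently
\begin{equation}\label{eq:lower}
\sum_j v(\phi_j/\psi_j)\leq\delta(v)+2n\eta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma_j\in K_j$ be the product of the first $j$ factors, with $\sigma_0=1$. Then $\sigma_j$ is a polynomial in $x_j$ of degree $pd_j-1$ with leading coefficient $\sigma_{j-1}$. By (\ref{eq:trace step}) and induction, $\Tr_j\sigma_j$ is a polynomial in $x_j$ of degree $d_j-1$ with leading coefficient $\Tr_{j-1}\sigma_{j-1}\neq0$. Proposition \ref{pr:system}(1) gives
\[
v(\Tr_j\sigma_j)\leq v(\Tr_{j-1}\sigma_{j-1})+v(\psi_j)+\eta,
\]
which proves the first statement. By Lemma \ref{lem:trace bound},
\[
(p-1)\delta(v)\geq v(\sigma)-p\,v(\Tr\sigma)\geq(p-1)\sum_jv(\phi_j/\psi_j)-pn\eta .
\]
Dividing by $p-1$ gives (\ref{eq:lower}).
\end{proof}

\subsection{$\delta(v)$ and the log discrepancy}\label{sub:compare}

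We now compare the left side of (\ref{eq:lower}) with log discrepancies. The outcome is Theorem \ref{th:valuative}.

\begin{lemma}\label{lem:residue}
For every nonzero $\gamma\in\mathbb Q^n$ there is a divisorial extension $w$ of $w_\gamma$ to $L$ with $A_{dx}(w)\leq\sum w(\phi_j/\psi_j)$.
\end{lemma}

\begin{proof}
Put $\phi_j':=\partial\phi_j/\partial x_j$, $u:=\prod\psi_j/\phi_j'$, and $\theta:=\bigwedge d\phi_j/\phi_j$. Then
\begin{equation}
u\theta=\Big(\prod_j\psi_j/\phi_j\Big)dx,
\end{equation}
so we must find $w$ with $A_{u\theta}(w)\leq0$.

We first compute the field trace of $u$. Let $L_j:=K_j(\phi_{j+1},\ldots,\phi_n)$. Then $L_j=L_{j-1}(x_j)$, and the minimal polynomial of $x_j$ over $L_{j-1}$ is $\phi_j(T)-\phi_j$. Since $\psi_j$ is monic of degree $d_j-1$, Euler's formula gives $\tr_{L_j/L_{j-1}}(\psi_j/\phi_j')=1$. The factors of $u$ with index less than $j$ lie in $L_{j-1}$. Hence
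\begin{equation}\label{eq:euler}
\tr_{L/L_0}(u)=1 .
\end{equation}

The valuation $w_\gamma$ is a positive multiple of $\ord_{D_0}$ for a toric divisor $D_0$, along which $\theta$ has a simple pole. Let $R_0$ be its valuation ring, $\varpi$ a uniformizer, and $R$ the integral closure of $R_0$ in $L$. The extensions of $w_\gamma$ correspond to the prime divisors $D$ above $D_0$ on the normalization of the toric model in $L$. Over a neighborhood of the generic point of $D_0$, this normalization is a finite separable morphism of smooth varieties. For such a morphism the different is generated by the Jacobian determinant \cite{St}. Thus $\ord_D(\varpi\theta)$ is the exponent at $D$ of the different of $R/R_0$.

If $u\theta$ had no pole along any $D$, then $u/\varpi$ would lie in the inverse different, and its trace would lie in $R_0$. By (\ref{eq:euler}) this trace is $1/\varpi$. So $\ord_D(u\theta)\leq-1$ for some $D$, as required.
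\end{proof}

\begin{theorem}\label{th:valuative}
Suppose that $(\A^n_k,\prod\fa_i^{c_i})$ is log canonical. Let $v$ be a valuation of $L$ with $v\geq0$ on $k[x]$ and $v(x_1)>0$. Then $\delta(v)\geq\sum c_iv(\fa_i)$.
\end{theorem}

\begin{proof}
Let $S$ consist of $x_1,\ldots,x_n$ and finitely many nonzero generators of each $\fa_i$. Fix $\eta>0$ and apply Proposition \ref{pr:system}. Put $N:=[L:L_0]$. For $f\in S':=S\cup\{\psi_1,\ldots,\psi_n\}$ let $a_1(f),\ldots,a_N(f)$ be the coefficients of its characteristic polynomial over $L_0$, and set $\lambda_f(\gamma):=w_\gamma(a_N(f))/N$. Let $\Gamma\subseteq\mathbb R^n$ be defined by
\begin{equation}
w_\gamma(a_i(f))\geq i\lambda_f(\gamma)\quad(f\in S',\ a_i(f)\neq0),\qquad \lambda_{x_j}(\gamma)\geq0\quad(1\leq j\leq n).
\end{equation}
All the functions of $\gamma$ here are continuous and piecewise linear with rational coefficients. Hence $\Gamma$ is a finite union of rational polyhedral cones, and its rational points are dense in it. By (N) and Proposition \ref{pr:system}(2), we have $\gamma^0\in\Gamma$ and $\lambda_f(\gamma^0)=v(f)$. Note that $\gamma^0\neq0$.

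Take a nonzero rational $\gamma\in\Gamma$ and let $w$ be given by Lemma \ref{lem:residue}. By (N) we have $w(f)=\lambda_f(\gamma)$ for all $f\in S'$. In particular $w(x_j)\geq0$, so $w$ has a center on $\A^n_k$. Therefore
\[
\sum_ic_iw(\fa_i)\leq A_{dx}(w)\leq\sum_j\big(\gamma_j-\lambda_{\psi_j}(\gamma)\big).
\]
Letting $\gamma$ tend to $\gamma^0$ gives $\sum c_iv(\fa_i)\leq\sum v(\phi_j/\psi_j)$. Now apply (\ref{eq:lower}) and let $\eta$ tend to $0$.
\end{proof}

\section{Passage to $F$ and main results}\label{sec:main}

We now take $k$ to be an algebraic closure of $F=\Fq((t))$. Put $O:=\Fq[[t]]$, let $\val$ be the valuation of $k$ with $\val t=1$, and let $|\cdot|:=q^{-\val}$. Varieties are geometrically integral, and log canonicity always refers to the base change to $k$. The letter $C$ denotes a constant which may change from line to line.

\subsection{Review of facts on arcs and measures}

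\subsubsection{}

Let $X$ be a smooth $k$-variety. An arc on $X$ is a $k[[\tau]]$-point, and the jet scheme $X_m$ parametrizes $k[\tau]/\tau^{m+1}$-points. A \textbf{cylinder} is the set of arcs lying over a constructible subset of some $X_m$, and its codimension is the codimension of that subset. For an irreducible closed cylinder $W$, let $\ord_W$ be the order of vanishing along a general arc of $W$. The following is Zhu's extension to arbitrary characteristic of a theorem of \cite{ELM}. It does not depend on resolution.

\begin{proposition}[\cite{Zh}, Theorem A]\label{pr:zhu}
If an irreducible closed cylinder $W$ does not dominate $X$, then $\ord_W$ is divisorial and $\codim W\geq A(\ord_W)$. Conversely, for each prime divisor $D$ over $X$ and each integer $e\geq1$ there is such a $W$ with $\ord_W=e\ord_D$ and $\codim W=eA(\ord_D)$.
\end{proposition}

It follows, on passing to irreducible components, that $(X,\prod\fa_i^{c_i})$ is log canonical if and only if
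\begin{equation}\label{eq:arcs}
\codim\{\text{arcs with }\ord\fa_i\geq m_i\text{ for all }i\}\geq\sum c_im_i
\end{equation}
for all integers $m_i\geq0$.

We also use the fact that $F$-pure pairs are log canonical, in the following form.

\begin{proposition}[\cite{Fe, HW}]\label{pr:fedder}
Let $x\in X$ be a closed point, let $Q>1$ be a power of $p$, and let $g\in\mathcal O_{X,x}$. If $g\notin\fm_x^{[Q]}$, then $(X,g^{1/(Q-1)})$ is log canonical in a neighborhood of $x$.
\end{proposition}

In particular, by quasi-compactness, every nonzero ideal sheaf has positive threshold.

\subsubsection{}

Let $X$ be a smooth $F$-variety. A measure on $X(F)$ is \textbf{smooth} if in analytic charts it is a locally constant nonnegative multiple of Haar measure. A \textbf{test measure} is a smooth measure with compact support. Densities are taken with respect to a nowhere vanishing smooth measure.

For $z\in X(F)$ let $\val\fa(z)$ be the least valuation at $z$ of a finite set of local generators of $\fa$, and put $|\fa|:=q^{-\val\fa}$. On a compact set, a different choice of generators changes $\val\fa$ by a bounded amount. This affects only the constants below.

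\begin{lemma}\label{lem:area}
Let $g_1,\ldots,g_n\in k[x]$. There is a constant $C$ such that for all integers $b_1,\ldots,b_n$,
\[
\int_{\{z\in O^n\,:\ \val g_j(z)\geq b_j\text{ for all }j\}}|\Jac g(z)|\,dz\leq Cq^{-\sum b_j}.
\]
\end{lemma}

\begin{proof}
The coefficients of the $g_j$ lie in a finite extension of $F$. Choose an $O$-basis $(e_\nu)$ of its ring of integers and write $g_j=\sum_\nu e_\nu g_{j\nu}$ with $g_{j\nu}\in F[x]$. On the domain of integration we have $\val g_{j\nu}\geq b_j$, and $|\Jac g|$ is at most the maximum of the $|\Jac(g_{1\nu_1},\ldots,g_{n\nu_n})|$. So we may assume $g_j\in F[x]$. By B\'ezout's theorem, each fiber of $g:F^n\to F^n$ has at most $\prod\deg g_j$ points where $\Jac g\neq0$. The lemma now follows from the change of variables formula.
\end{proof}

\subsection{Volumes and thresholds}

\subsubsection{The volume estimate}

\begin{theorem}\label{th:volume}
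Let $X$ be a smooth $F$-variety and suppose that $(X,\prod_{i=1}^l\fa_i^{c_i})$ is log canonical. Let $\mu$ be a test measure on $X(F)$ and let $\eta>0$. There is a constant $C$ such that for all integers $m_i\geq0$,
\begin{equation}\label{eq:volume}
\mu\{z:\val\fa_i(z)\geq m_i\text{ for all }i\}\leq C\,q^{-\sum c_im_i+\eta\max m_i}.
\end{equation}
\end{theorem}

\begin{proof}
We first treat $X=\A^{n-1}$, with coordinates $x_2,\ldots,x_n$. After rescaling we may assume that $\mu$ is Haar measure on $O^{n-1}$. Adjoin a variable $x_1$, and put $\fa_0:=(x_1)$ and $c_0:=1$. By (\ref{eq:arcs}) the pair $(\A^n,\prod_{i=0}^l\fa_i^{c_i})$ is log canonical. Put $m=m_0:=\max_{i\geq1}m_i$ and
\[
Z(m_0,\ldots,m_l):=\{z\in O^n:\val z_1=m,\ \val\fa_i(z)\geq m_i\text{ for all }i\}.
\]
The volume of this set is $(1-q^{-1})q^{-m}$ times the left side of (\ref{eq:volume}). Since $\eta$ is arbitrary, it suffices to prove for large $m$ that
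\begin{equation}\label{eq:goal}
\operatorname{vol}Z(m_0,\ldots,m_l)\leq C\,m^nq^{-\sum_{i\geq0}c_im_i+\eta m}.
\end{equation}

Call $(z,m_0,\ldots,m_l)$ a \emph{sample} if $m\geq1$ and $z\in Z(m_0,\ldots,m_l)$. Say that a pair $(g,H)$, with $g\in k[x]^n$ and $H$ a positive integer, \emph{covers} the sample if
\begin{equation}\label{eq:cover}
\sum_{j=1}^n\min\big(\val g_j(z),Hm\big)-\val\Jac g(z)\geq\sum_{i\geq0}c_im_i-\eta m .
\end{equation}
We claim that finitely many pairs suffice to cover all samples with $m$ sufficiently large.

Suppose not. Then for each finite set of pairs and each $N$, the set of samples with $m\geq N$ which are covered by none of these pairs is nonempty. These sets have the finite intersection property, so they all belong to one ultrafilter $\mathcal U$. For $f\in k[x]$ define
\[
v(f):=\lim_{\mathcal U}\frac{\val f(z)}m,\qquad\lambda_i:=\lim_{\mathcal U}\frac{m_i}m\in[0,1].
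\]
Since $m\to\infty$ along $\mathcal U$, the function $v$ takes values in $[0,\infty]$ and vanishes on $k^\times$. It satisfies the axioms of a valuation, except that it may be infinite on nonzero elements. Also $v(x_1)=1$ and $v(\fa_i)\geq\lambda_i$. We will find $(g,H)$ with $v(\Jac g)<\infty$ and
\begin{equation}\label{eq:limit}
\sum_j\min\big(v(g_j),H\big)-v(\Jac g)>\sum_ic_i\lambda_i-\eta .
\end{equation}

If $v$ is finite on $k[x]\setminus\{0\}$, it extends to a valuation of $L$. Then (\ref{eq:limit}) follows from Theorem \ref{th:valuative} and Lemma \ref{lem:jacobian}, with $H\geq\max v(g_j)$. Otherwise let $f\neq0$ have least degree among the polynomials with $v(f)=\infty$. Then $f$ is not a $p$th power. As $k$ is perfect, some $\partial f/\partial x_j$ is nonzero, and by minimality its value is finite. Obtain $g$ from $(x_1,\ldots,x_n)$ by replacing $x_j$ with $f$. Then (\ref{eq:limit}) holds for large $H$.

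By (\ref{eq:limit}), the samples covered by $(g,H)$ form a member of $\mathcal U$. By construction, so do the samples not covered by $(g,H)$. This contradiction proves the claim.

Now fix $m_0,\ldots,m_l$ with $m$ large. Sort the points $z\in Z(m_0,\ldots,m_l)$ according to a covering pair $(g,H)$ from our finite set and the integers
\[
b_j:=\big\lfloor\min\big(\val g_j(z),Hm\big)\big\rfloor .
\]
The $b_j$ are bounded below, so there are at most $Cm^n$ classes. On each class we have $\val g_j\geq b_j$, and (\ref{eq:cover}) gives
\[
|\Jac g|\geq q^{-\sum b_j-n+\sum c_im_i-\eta m}.
\]
By Lemma \ref{lem:area} each class has volume at most $Cq^{-\sum c_im_i+\eta m}$. This proves (\ref{eq:goal}).

For general $X$ the statement is local, so we may assume that $X$ is closed in $\A^N$, of codimension $e\geq1$ and with ideal $I$. Let $\fb_i\supseteq I$ be the preimage of $\fa_i$. Consider the arcs of $\A^N$ with $\ord I\geq m$ and $\ord\fb_i\geq m_i$ for all $i$. Raising $m$ if necessary, which does not change this set, we may assume $m\geq\max m_i$. Modulo $\tau^m$ these arcs are exactly the jets of $X$ with $\ord\fa_i\geq m_i$. So they have codimension at least $em+\sum c_im_i$, and $(\A^N,I^e\prod\fb_i^{c_i})$ is log canonical by (\ref{eq:arcs}).

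Near a point of $X(F)$ choose analytic coordinates $(z,y)$ on $F^N$ in which $X(F)$ is given by $y=0$. Put $m:=\max m_i$. If $\val\fa_i(z)\geq m_i$ for all $i$ and $y\in(t^{m+C}O)^e$, then $\val I\geq m$ and $\val\fb_i\geq m_i$ at $(z,y)$. Apply the case of affine space to this set of points and cancel the factor $q^{-em}$. This gives (\ref{eq:volume}).
\end{proof}

\subsubsection{The threshold}

\begin{theorem}\label{th:threshold}
Let $\fa$ be a nonzero ideal sheaf on a smooth $F$-variety $X$. Then $|\fa|^{-s}$ is locally integrable on $X(F)$ for all $0\leq s<\lct(\fa)$. Moreover $\lct(\fa)=\inf_E\lct_E(\fa)$, where $E$ runs over the finite extensions of $F$.
\end{theorem}

\begin{proof}
Choose $c$ and $\eta>0$ with $s+\eta<c<\lct(\fa)$. For a test measure $\mu$, Theorem \ref{th:volume} gives $\mu\{\val\fa\geq m\}\leq Cq^{-(c-\eta)m}$. Hence $\sum_mq^{sm}\mu\{\val\fa\geq m\}$ converges, which proves the first statement. It applies equally to each $E$.

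The opposite inequality is standard. Let $s>\lct(\fa)$ and choose a divisor $D$ over $X_k$ with $A(\ord_D)<s\ord_D\fa$. There is a birational morphism $X'\to X_k$, not necessarily proper, such that $X'$ is smooth, $D=\{z=0\}$ is a smooth divisor on $X'$, and the pullback of $\fa$ and the Jacobian ideal are generated by powers of $z$. These data are defined over a finite extension $E$ with $D(E)\neq\emptyset$. Near a point of $D(E)$ the integrand pulls back to a positive multiple of $|z|^{A(\ord_D)-1-s\ord_D\fa}$, which is not integrable. So $\lct_E(\fa)\leq s$.
\end{proof}

\begin{corollary}\label{cor:count}
Let $Z$ be a nonempty scheme of finite type over $\Fq$ and let $\eta>0$. There is a constant $C$ such that $\#Z(\Fq[t]/t^m)\leq Cq^{\dim Z_{m-1}+\eta m}$ for all $m\geq1$.
\end{corollary}

\begin{proof}
We may assume that $Z\subset\A^n$ is defined by a nonzero ideal $\fa$. Put $c:=\lct(\fa)$. The number of points is $q^{nm}$ times the volume of $\{z\in O^n:\val\fa(z)\geq m\}$, so it is at most $Cq^{(n-c+\eta/2)m}$. Choose $D$ with $A(\ord_D)\leq(c+\eta/2)\ord_D\fa$. Proposition \ref{pr:zhu}, with $e=\lceil m/\ord_D\fa\rceil$, gives $\dim Z_{m-1}\geq(n-c-\eta/2)m-A(\ord_D)$.
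\end{proof}

\subsection{Pushforwards}

\subsubsection{The pushforward theorem}

Let $\pi:X\to Y$ be a morphism of smooth $F$-varieties, with $\dim X=n$ and $\dim Y=d\geq1$. Let $J$ be the ideal generated by the $d\times d$ minors of the differential of $\pi$. For $y\in Y(k)$ let $I_y$ be the ideal of the fiber over $y$.

\begin{definition}
Let $\epsilon\geq0$. We say that $\pi$ satisfies $(\mathrm C_\epsilon)$ if
\begin{equation}\label{eq:C}
\codim\{\text{arcs with }\ord I_y\geq a\text{ and }\ord J\geq b\}\geq da+\epsilon b
\end{equation}
for all $y\in Y(k)$ and all integers $a\geq b\geq0$. We say that $\pi$ is \textbf{jet-flat} if it satisfies $(\mathrm C_0)$.
\end{definition}

By (\ref{eq:arcs}), condition $(\mathrm C_\epsilon)$ says that each pair $(X,I_y^{\,d}(I_y+J)^\epsilon)$ is log canonical. Jet-flatness says that all jet schemes of all nonempty geometric fibers have the expected dimension. The cases $a=1,2$ show that a jet-flat morphism is flat and generically smooth, so that $J\neq0$.

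\begin{theorem}\label{th:push}
\leavevmode
\begin{enumerate}
\item $\pi$ is jet-flat if and only if, for every finite extension $E/F$ and every test measure $\mu$ on $X(E)$, the measure $\pi_*\mu$ has a density which lies in $L^r$ for all $1\leq r<\infty$.
\item Suppose that $\pi$ satisfies $(\mathrm C_\epsilon)$ with $\epsilon>0$. Then for every test measure $\mu$ on $X(F)$ the density of $\pi_*\mu$ is continuous, and is H\"older of every positive exponent less than $\epsilon/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $(\mathrm C_\epsilon)$ for some $\epsilon\geq0$. The assertions about densities are local on $X(F)$. Composing with \'etale coordinates on $Y$ preserves $(\mathrm C_\epsilon)$, so we may assume $Y=\A^d$. We may also assume that $\mu$ is Haar measure on a chart $\Omega\cong O^n$ on which $\pi$ is given by convergent power series with coefficients in $O$. Let $\Omega_b\subseteq\Omega$ be the set where the least valuation of a maximal minor of the differential, computed in this chart, is $b$. On $\Omega_b$ the function $\val J$ differs from $b$ by a bounded amount. The sets $\Omega_b$, $b\geq0$, cover $\Omega$ up to a null set.

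We first show that $\pi_*(\mu|_{\Omega_b})$ has a density $\rho_b$ which is constant on cosets of $t^{2b+1}O^d$. Let $z\in\Omega_b$ and let $P$ be the Jacobian matrix at $z$. Then $z+t^{b+1}O^n\subseteq\Omega_b$, and there is an integral matrix $P'$ with $PP'=t^b\cdot\mathrm{Id}$. For $u\in O^n$ we have
\begin{align*}
\pi(z+t^{b+1}u)&=\pi(z)+t^{b+1}Pu+t^{2b+2}R(u)\\
&=\pi(z)+t^{b+1}P\big(u+tP'R(u)\big),
\end{align*}
where $R$ has integral coefficients. The map $u\mapsto u+tP'R(u)$ is a bijective isometry of $O^n$. So the measure on this ball pushes forward to a uniform measure on a coset of the lattice $t^{b+1}PO^n$, and this lattice contains $t^{2b+1}O^d$.

Next we bound $\rho_b$. Fix an integer $r\geq2$. On $X^r$ let $\mathfrak d$ be the ideal defining the locus $\pi(z_1)=\cdots=\pi(z_r)$, and let $\mathfrak j$ be the sum of $\mathfrak d$ and the $r$ pullbacks of $J$. We claim that
\begin{equation}\label{eq:power}
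\big(X^r,\ \mathfrak d^{\,d(r-1)}\,\mathfrak j^{\,\epsilon(r-1)}\big)\text{ is log canonical}.
\end{equation}
Since $\mathfrak d\subseteq\mathfrak j$, it suffices to check (\ref{eq:arcs}) for orders $a\geq b$ with $a\geq1$. Let $W\subseteq X_{a-1}$ be the closed set of jets with $\ord J\geq b$. The substitutions $\tau\mapsto\lambda\tau$, $\lambda\in k$, preserve $W$ and commute with the map $W\to Y_{a-1}$. They are automorphisms for $\lambda\neq0$ and produce constant jets for $\lambda=0$. By upper semicontinuity, the fiber dimension of $W\to Y_{a-1}$ at any point is at most its fiber dimension at a constant jet. So by (\ref{eq:C}) every fiber has codimension at least $da+\epsilon b$ in $X_{a-1}$. Once the jet of $z_1$ is fixed, each of the other $r-1$ jets lies in such a fiber. This proves (\ref{eq:power}).

Put $a:=2b+1$. Since $\rho_b$ is constant on cosets of $t^aO^d$, we have
\begin{align*}
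q^{-da}\|\rho_b\|_\infty^r&\leq\int\rho_b^{\,r}\\
&=q^{da(r-1)}\,\mu^{\otimes r}\{(z_i)\in\Omega_b^r:\pi(z_i)\equiv\pi(z_1)\bmod t^a\text{ for all }i\}\\
&\leq Cq^{-\epsilon(r-1)b+a}\quad\text{(by (\ref{eq:power}) and Theorem \ref{th:volume} with $\eta=1$)}.
\end{align*}
Taking $r$ large, we obtain for every $\eta>0$ a constant $C_\eta$ with
\begin{equation}\label{eq:sup}
\|\rho_b\|_\infty\leq C_\eta\,q^{-(\epsilon-\eta)b}\quad\text{for all }b\geq0 .
\end{equation}

The density of $\pi_*\mu$ is $\rho:=\sum_b\rho_b$. If $0<\eta<\epsilon$, this series converges uniformly. If $y\equiv y'\bmod t^N$, then only the terms with $b\geq N/2$ contribute to $\rho(y)-\rho(y')$. Hence this difference is at most $Cq^{-(\epsilon-\eta)N/2}$ in absolute value, which proves (2).

Now let $\epsilon=0$. Since $\lct(J)>0$, Theorem \ref{th:volume} gives $\|\rho_b\|_1=\mu(\Omega_b)\leq Cq^{-\kappa b}$ for some $\kappa>0$. For $1\leq r<\infty$ we have $\|\rho_b\|_r^r\leq\|\rho_b\|_\infty^{r-1}\|\rho_b\|_1$. By (\ref{eq:sup}) with $\eta$ small, $\sum_b\|\rho_b\|_r$ converges. The same argument applies over each $E$, and this proves the forward implication in (1).

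Conversely, assume that the densities lie in all $L^r$. Then $\pi$ is not constant. Let $y\in Y(k)$, and let $E$ be any finite extension over which $y$ is defined. In local coordinates on $Y(E)$, the function $y'\mapsto|y'-y|^{-s}$ with $0<s<d$ lies locally in $L^{1+\eta}$ for some $\eta>0$. By H\"older's inequality, $|I_y|^{-s}$ is locally integrable on $X(E)$. Theorem \ref{th:threshold} now gives $\lct(I_y)\geq d$, so $\pi$ is jet-flat.
\end{proof}

\subsubsection{Frobenius split fibers}

The fibers of a flat morphism of smooth varieties are local complete intersections. For such schemes $F$-rationality is the same as strong $F$-regularity. (In these terms the letter $F$ refers to Frobenius and not to the field.)

\begin{corollary}\label{cor:split}
Let $\pi:X\to Y$ be a flat morphism of smooth $F$-varieties and let $\mu$ be a test measure on $X(F)$. If the geometric fibers of $\pi$ are locally Frobenius split, then $\pi_*\mu$ has a density in $L^r$ for all $r<\infty$. If they are $F$-rational, then the density is H\"older continuous.
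\end{corollary}

\begin{proof}
We may assume that $X$ is affine and $Y=\A^d$. For $x\in X(k)$ put $y:=\pi(x)$ and $g_x:=\prod_{i=1}^d(\pi_i-y_i)\in I_y^{\,d}$. In the first case Fedder's criterion \cite{Fe} gives $g_x^{p-1}\notin\fm_x^{[p]}$. So $(\mathrm C_0)$ holds by Proposition \ref{pr:fedder}.

In the second case the fiber is normal at $x$, so some $h\in J$ is nonzero in its local ring at $x$, which is a domain. By strong $F$-regularity and the criterion of \cite{Gl}, there is a power $Q>1$ of $p$ with
\begin{equation}\label{eq:glassbrenner}
h\,g_x^{Q-1}\notin\fm_x^{[Q]}.
\end{equation}
In \'etale coordinates, the Taylor coefficients of $hg_x^{Q-1}$ at $x$ are regular functions of $x$. Thus (\ref{eq:glassbrenner}) is an open condition on $x$ for fixed $h$ and $Q$, and finitely many pairs $(h,Q)$ serve for all $x$. If $Q_0$ is the largest $Q$ that occurs, Proposition \ref{pr:fedder} gives $(\mathrm C_\epsilon)$ with $\epsilon=1/(Q_0-1)$. In both cases Theorem \ref{th:push} applies.
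\end{proof}

\begin{remarks}\label{rem:end}
\leavevmode
\begin{enumerate}
\item The bound $\epsilon/2$ in Theorem \ref{th:push}(2) cannot be raised. The determinant of $2\times2$ matrices satisfies $(\mathrm C_2)$, as one sees by blowing up the origin. It sends Haar measure on the integral matrices to a measure whose density at $y\in O$ is $(1+q^{-1})(1-q^{-1}|y|)$.

\item In characteristic zero, a morphism is flat with fibers having rational singularities exactly when $(\mathrm C_\epsilon)$ holds for some $\epsilon>0$. This follows from Musta\c t\u a's criterion \cite{Mu} and log resolution in families. For the theory of $L^r$ densities in characteristic zero see \cite{GHS}.

\item In characteristic $p$ one could impose only the condition in Musta\c t\u a's criterion, namely that in each fiber the jets over the singular locus have less than the expected dimension. We do not know whether this implies $(\mathrm C_\epsilon)$ for some $\epsilon>0$. Under this weaker hypothesis we obtain densities in every $L^r$ with $r<\infty$, but we do not prove continuity. Nor do we prove a converse to Theorem \ref{th:push}(2).

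\item The constants in Theorem \ref{th:volume} come from a compactness argument and are not effective. Theorem \ref{th:threshold} shows that the zeta functions $\int|\fa|^s\,d\mu$ are holomorphic for $\operatorname{Re}s>-\lct(\fa)$, but our method does not address their rationality.
\end{enumerate}
\end{remarks}

\end{document}
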